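\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ouralg}{\textsc{Ratchet}\xspace}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{COST}}

\algnewcommand\algorithmicforeach{\textbf{for each}}
\algdef{S}[FOR]{ForEach}[1]{\algorithmicforeach\ #1\ \algorithmicdo}

\title{Online $k$-Taxi on General Metrics: A Tight Bound of $\Theta(2^k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the ``hard'' online $k$-taxi problem, $k$ taxis in a metric space carry a sequence of passengers, and an algorithm pays for the distance its taxis drive empty. The best competitive ratios known on general metrics are $81^{k-1}$ for deterministic algorithms and $9^{k-1}$ for randomized ones, against a lower bound of $\Omega(2^k)$ for adaptive adversaries.

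We give a deterministic $O(2^k)$-competitive algorithm for every metric space, which is optimal up to a constant factor. For three taxis, a simplified version of the algorithm has ratio below $31.56$. No deterministic algorithm can achieve $29.94$.
\end{abstract}

\section{Introduction}

The $k$-taxi problem goes back to Karloff and to Fiat, Rabani and Ravid~\cite{FRR90}. An online algorithm controls $k$ taxis in a metric space. Passengers appear one after another, each asking to be carried from a point $r$ to a point $s$, and the algorithm has to commit a taxi to each passenger before it sees the next one. If $r=s$ throughout, this is the $k$-server problem.

The difficulty of the problem depends on what is charged. The ``easy'' version charges all travel, and it has the same competitive ratio as the $k$-server problem~\cite{CK19}. This paper is about the ``hard'' version, which charges only travel without a passenger. Here Coester and Koutsoupias~\cite{CK19} proved a lower bound of $2^k-1$, which holds even for randomized algorithms against adaptive online adversaries. For deterministic algorithms, Coester and Tudose~\cite{CT26} raised it to $D_k=\Theta(2^k)$, where $D_1=1$ and $D_{k+1}=2D_k+\sqrt{8+8D_k}+3$.

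Upper bounds for general metrics were long confined to two taxis, for which the optimal deterministic ratio is $9$~\cite{CK19}. Coester and Poon~\cite{CP26} gave an $O(1)$-competitive algorithm for three taxis and asked for a ratio depending only on $k$ in general. Coester, Huang and Poon~\cite{CHP26} recently answered this question. Their randomized algorithm is $9^{k-1}$-competitive against adaptive online adversaries, and derandomizing it gives ratio $81^{k-1}$. This left the base of the exponential for deterministic algorithms anywhere between $2$ and $81$. We close the gap up to a constant factor.

\begin{theorem}\label{thm:main}
For every $k\ge1$, there is a deterministic online algorithm for the $k$-taxi problem that is $2^{k+13}$-competitive on every metric space.
\end{theorem}

The competitive ratio on general metrics is therefore $\Theta(2^k)$, both for deterministic algorithms and for randomized algorithms against adaptive online adversaries. We have not optimized the constant $2^{13}$. For moderate $k$, a special case of the algorithm has a better guarantee.

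\begin{theorem}\label{thm:single}
For every $k\ge1$ and $\alpha\in(1,2]$, there is a deterministic online algorithm for the $k$-taxi problem whose competitive ratio on every metric space is at most
\[
\frac{2\alpha(1+\alpha)^{k-1}-\alpha-1}{\alpha-1}.
\]
It needs one shortest path computation per request.
\end{theorem}

For $k=2$ and $\alpha=2$, this is the optimal ratio $9$. For $k=3$ and $\alpha=5/3$, it is $284/9<31.56$, to be compared with the lower bound $D_3=21+4\sqrt5>29.94$. For $k\ge2$ and $\alpha=1+2/k$, it is at most $e(k+2)2^{k-1}$. Neither theorem needs an additive constant.

\subsection*{Additional Related Work}

Ratio $2^k-1$ was already known on hierarchically separated trees~\cite{CK19,BCN23}. Against oblivious adversaries, there are several randomized algorithms whose ratios depend on the number of points or on the aspect ratio of the metric~\cite{CK19,BBCS21,BCN23,GKP24}. For the $k$-server problem, Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} recently showed that the deterministic ratio is exactly $k$. We do not use their result.

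Width-$k$ layered graph traversal reduces to the deterministic $k$-taxi problem~\cite{CK19}. For that special case, Burley~\cite{Bur96} obtained ratio $O(k2^k)$ with the generalized work function algorithm, and Coester and Tudose~\cite{CT26} obtained $O(2^k)$. Theorems~\ref{thm:single} and~\ref{thm:main} extend these two bounds to the $k$-taxi problem.

Our algorithm borrows from two sources. The way it serves a request is the augmentation step of Raghvendra's algorithm for online metric matching~\cite{Rag16}, a form of the Hungarian method~\cite{Kuh55} with relaxed dual constraints. The algorithm of Theorem~\ref{thm:single} is Raghvendra's algorithm with a new server added at each drop-off, so only its analysis is new. From Coester and Tudose~\cite{CT26} we take two ideas: switching thresholds should tend to $1$ at higher levels, and edge lengths may be distorted by a constant factor to accommodate changes of level. Their levels come from the depth in a tree. There is no such tree in our setting, and we read the levels off an auxiliary offline solution. Geometric weights on ranks also occur in~\cite{CHP26}, where they set the probabilities with which the online taxis are chosen.

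\section{Preliminaries}

Let $(S,d)$ be a metric space. The taxis start at points $s_{1-k},\dots,s_0$, and the requests are $(r_1,s_1),\dots,(r_T,s_T)$. In \emph{step} $t$, an algorithm moves a taxi to $r_t$, paying the distance, and this taxi is then relocated to $s_t$ for free. We write $\cost$ for the total cost of the online algorithm and $\OPT$ for the least cost of any solution. To prove that an algorithm is $\kappa$-competitive, we show that $\cost\le\kappa\cdot\OPT$ on every instance. Intervals such as $(x,y]$ are sets of integers.

\paragraph{The request graph.}
Let $G_t$ be the bipartite graph with \emph{drop-offs} $1-k,\dots,t$ on one side and \emph{pick-ups} $1,\dots,t$ on the other. The initial positions count as drop-offs. There is an edge $e=(i,v)$ between drop-off $i$ and pick-up $v$ whenever $i<v$, and its \emph{length} is $d(e)=d(s_i,r_v)$.

A \emph{$t$-matching} is a matching in $G_t$ that covers all pick-ups. It leaves exactly $k$ drop-offs uncovered, and we call these \emph{free}. Drop-off $t$ is always one of them. For $x\le t$, the $x$-matching $M|_x$ consists of the edges of $M$ at the pick-ups $1,\dots,x$.

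A $T$-matching describes a solution in which each request is served from the drop-off matched to it. Conversely, given a solution, we can match each pick-up to the previous drop-off of the taxi that serves it. By the triangle inequality, this matching is no longer than the cost of the solution. Hence $\OPT$ is the minimum length of a $T$-matching.

\paragraph{Ranks.}
The \emph{rank} of a drop-off $i$ in a $t$-matching $M$ is the number of free drop-offs that come after it:
\[
\rho_M(i)=k-\bigl|\{i'\le i : i'\text{ is free in }M\}\bigr|.
\]
Part~(ii) of the next lemma says that $\rho_M(x)$ is the number of taxis that $M$ still uses after step $x$.

\begin{lemma}\label{lem:rank}
Let $M$ be a $t$-matching and let $0\le x\le t$.
\begin{enumerate}[(i)]
\item The function $\rho_M$ is non-increasing, and $1\le\rho_M(i)\le k$ for $i<t$.
\item Exactly $\rho_M(x)$ edges $(i,v)\in M$ satisfy $i\le x<v$.
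\item For all $i\le x$, we have $\rho_{M|_x}(i)\le\rho_M(i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(i) holds because drop-off $t$ is free. For~(ii), consider the $k+x$ drop-offs $i\le x$. Of these, $x$ are matched to the pick-ups $1,\dots,x$ and $k-\rho_M(x)$ are free. The rest are matched to later pick-ups. For~(iii), a drop-off $i'\le x$ that is free in $M$ is also free in $M|_x$.
\end{proof}

\paragraph{Alternating paths.}
An \emph{$M$-path} is a simple path $v_0,i_0,v_1,i_1,\dots,v_m,i_m$ with $m\ge 0$ that starts at a pick-up $v_0$ and has $(i_h,v_h)\in M$ for all $h$.

\section{An Algorithm for \texorpdfstring{$\boldsymbol{k}$}{k}-Taxi on General Metrics}

Our algorithm is called \ouralg, since the numbers it maintains move in only one direction. Its parameters are \emph{tolerances} $1\ge\mu_1\ge\dots\ge\mu_k>0$. From these we derive
\[
\alpha_j=1+\mu_j,\qquad \omega_0=1,\qquad \omega_j=(1+\alpha_j)\,\omega_{j-1}\qquad(1\le j\le k).
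\]
Note that $\omega_j\ge2\omega_{j-1}$. Theorem~\ref{thm:main} uses $\mu_j=1/j^2$, and Theorem~\ref{thm:single} uses equal tolerances.

\subsection{Overview}

After step $t$, \ouralg holds a $t$-matching $F$, and its taxis stand at the free drop-offs of $F$. The matching is not a record of the actual moves, and the algorithm keeps revising it. When a request arrives, \ouralg augments $F$ along a path from the new pick-up to a free drop-off, and sends the taxi that stands there. The distance driven is at most the length of this path.

To avoid switching back and forth between solutions of similar cost, the algorithm treats edges outside $F$ as more expensive than they are. Every edge has a \emph{level}, and at level $j$ the surcharge is a factor $\alpha_j$. Edges rise to higher levels over time, so the surcharge on old edges is small.

The levels are governed by a second matching, the \emph{leader}. It minimizes a weighted cost in which an edge counts $\omega_j$ times if its drop-off has rank $j$. The weighted cost of the leader is also the potential in our analysis. For summable tolerances, it is $O(2^k)\cdot\OPT$.

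\subsection{Intuition}

This subsection is informal, and the proofs do not rely on it.

Consider the alternating path between $F$ and the leader that starts at the new pick-up. Suppose its leader edges have total cost $a$, its edges in $F$ have total cost $b$, and all its drop-offs have rank and level $j$. The algorithm values this path at $\alpha_ja-b$. Now delete the new pick-up and switch the leader along the path, but only as far as the path's \emph{oldest} drop-off. That drop-off becomes free, so all ranks on the path fall by one. Even if the resulting matching contained every edge of the path, it would be cheaper than the leader by
\[
\omega_ja-\omega_{j-1}(a+b)=\omega_{j-1}(\alpha_ja-b).
\]
So the potential must have grown by this amount when the request arrived. This is why the weights roughly double from one rank to the next.

With a single tolerance $\mu$, the total movement is about $1/\mu$ times the total value of the chosen paths. The resulting ratio is about $(2+\mu)^k/\mu$, which is of order $k2^k$ at best. To remove the factor $k$, we need summable tolerances, and we must show that the small ones cause little movement.

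For this we use the dual variables of the matching problem, which we call prices. An edge of level $j$ can leave $F$ only after the price difference across it has shrunk by a $\mu_j$ fraction of its length. Since prices never fall, the total shrinkage on the edges older than step $x$ is controlled by a few prices, one for each taxi that the leader uses after step $x$. If there are $J$ such taxis, the calculation above bounds each of these prices by about $2^{-J}$ times the growth of the potential. We arrange that $J\ge j$ for edges of level $j$. Level $j$ then causes movement of only $O(j2^{-j}/\mu_j)$ times the potential.

\subsection{Algorithm Description}

Besides $F$, the algorithm maintains the following.
\begin{itemize}
\item A \emph{price} $p(v)$ for each pick-up and a price $q(i)$ for each drop-off. The \emph{gap} of an edge $e=(i,v)$ is $g(e)=p(v)-q(i)$.
\item A \emph{cost} $c(e)$ for each edge. It starts at $d(e)$ and may later be raised.
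\item \emph{Markers} $\tau_1,\dots,\tau_k$, which point to past steps and need not be sorted. The \emph{level} of an edge $e=(i,v)$ is $\lambda(e)=\max\{j: i\le\tau_j\}$.
\end{itemize}
The \emph{residual graph} has one arc for each edge $e=(i,v)$. If $e\notin F$, the arc leads from $v$ to $i$ and has weight $\alpha_{\lambda(e)}c(e)-g(e)$. If $e\in F$, it leads from $i$ to $v$ and has weight $g(e)-c(e)$. Algorithm~\ref{alg:main} gives the pseudocode. Shortest paths are taken to be simple, and ties are broken by any fixed rule.

\begin{algorithm}
\caption{\ouralg}\label{alg:main}
\begin{algorithmic}[1]
\State $F\gets\emptyset$; \ $q(i)\gets0$ for $1-k\le i\le0$; \ $\tau_j\gets0$ for $1\le j\le k$
\ForEach{request $(r_t,s_t)$}
  \State $p(t)\gets0$; \ $q(t)\gets0$; \ $c(e)\gets d(e)$ for each new edge $e$ \label{line:new}
  \State $\delta(w)\gets$ the distance from pick-up $t$ to $w$ in the residual graph, for each vertex $w$ \label{line:search}
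  \State $i^*\gets$ a drop-off not covered by $F$ for which $\delta(i^*)$ is smallest
  \State $P\gets$ a shortest path from pick-up $t$ to $i^*$ in the residual graph
  \State raise the price of each vertex $w$ by $\max(0,\delta(i^*)-\delta(w))$ \label{line:prices}
  \State $F\gets F\mathbin{\triangle}P$; \ serve the request with the taxi at $s_{i^*}$ \label{line:augment}
  \State $M_t\gets$ a $t$-matching $M$ minimizing $\sum_{(i,v)\in M}\omega_{\rho_M(i)}\,c(i,v)$ \Comment{the leader} \label{line:leader}
  \State $\tau_j\gets t$ for each $j$ with $\rho_{M_t}(\tau_j)\ge j$ \label{line:markers}
  \State $c(e)\gets\max\bigl(c(e),\,g(e)/\alpha_{\lambda(e)}\bigr)$ for each edge $e$ \Comment{with the new levels} \label{line:costs}
\EndFor
\end{algorithmic}
\end{algorithm}

By Lemma~\ref{lem:rank}(i), line~\ref{line:markers} always sets $\tau_1$ to $t$, so every edge has a level. Prices, costs, markers and levels never decrease. We say that a vertex $w$ is \emph{reached} in a step if $\delta(w)\le\delta(i^*)$. Only reached vertices change their price.

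The following claim shows in particular that the arc weights in line~\ref{line:search} are non-negative.

\begin{claim}\label{cl:invariant}
The following hold after each of the lines~\ref{line:new}, \ref{line:prices}, \ref{line:augment} and~\ref{line:costs}.
\begin{enumerate}[(i)]
\item Every edge satisfies $g(e)\le\alpha_{\lambda(e)}c(e)\le2d(e)$ and $c(e)\ge d(e)$.
\item Every edge of $F$ satisfies $g(e)\ge c(e)$.
\item All prices are non-negative, and drop-offs not covered by $F$ have price $0$.
\end{enumerate}
Moreover, line~\ref{line:prices} does not increase the gap of any edge of $F$, and it gives weight $0$ to all arcs on shortest paths from pick-up $t$ to reached vertices.
\end{claim}
\begin{proof}
We use induction over the run. A new edge has $g(e)\le0$ and $c(e)=d(e)$, so line~\ref{line:new} preserves (i)--(iii).

Let $\pi(w)$ be the amount by which line~\ref{line:prices} raises the price of $w$. The weight $z$ of an arc from $w$ to $w'$ becomes $z-\pi(w)+\pi(w')$. This is non-negative because $\delta(w')\le\delta(w)+z$, and it is zero on a shortest path to a reached vertex. If $(i,v)\in F$, then the only arc into $v$ comes from $i$. Hence $\delta(v)\ge\delta(i)$ and $\pi(v)\le\pi(i)$, so the gap of $(i,v)$ does not increase. Uncovered drop-offs have $\pi=0$ by the choice of $i^*$. This proves all assertions about line~\ref{line:prices}.

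The edges that enter $F$ in line~\ref{line:augment} have $g(e)=\alpha_{\lambda(e)}c(e)\ge c(e)$, and no drop-off becomes uncovered. So this line preserves (i)--(iii) as well.

Finally, suppose line~\ref{line:markers} takes the level of $e$ from $j$ to $j'\ge j$, and let $c'(e)$ be its cost after line~\ref{line:costs}. Then $\alpha_{j'}c'(e)=\max(\alpha_{j'}c(e),g(e))$ lies between $g(e)$ and $\alpha_jc(e)$, which gives~(i). If $e\in F$, then $g(e)\ge c(e)\ge0$ implies $g(e)\ge c'(e)$, which gives~(ii).
\end{proof}

\subsection{Analysis}\label{sec:analysis}

We write $c_t$ and $\lambda_t$ for the costs and levels in force during lines~\ref{line:search}--\ref{line:leader} of step $t$. We write $p_t,q_t,g_t,F_t$ for the prices, gaps and matching at the end of step $t$. Let $\rho_t=\rho_{M_t}$, and define the potential by $\Phi_0=0$ and
\begin{equation}\label{eq:potential}
\Phi_t=\sum_{(i,v)\in M_t}\omega_{\rho_t(i)}\,c_t(i,v).
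\end{equation}

Lines~\ref{line:leader}--\ref{line:costs} of the last step have no effect on the cost, so we may adopt a special convention for that step. We let $M_T$ be a $T$-matching of length $\OPT$, and we let $\rho_T$ be the constant function $k$. We define $\Phi_T$ by~\eqref{eq:potential} and use $\rho_T$ in line~\ref{line:markers}, so all markers move to $T$. For every $t\ge1$, the function $\rho_t$ is then non-increasing and satisfies $\rho_{M_t}\le\rho_t\le k$. By Claim~\ref{cl:invariant}(i),
\begin{equation}\label{eq:final}
\Phi_T\le2\omega_k\cdot\OPT.
\end{equation}

The \emph{slip} of an edge $e\in F_{t-1}$ in step $t$ is $g_{t-1}(e)-g_t(e)$. It is non-negative by Claim~\ref{cl:invariant}. The total slip at level $j$ is
\[
\Sigma_j=\sum_{t=1}^T\ \sum_{e\in F_{t-1}:\ \lambda_t(e)=j}\bigl(g_{t-1}(e)-g_t(e)\bigr).
\]
We first bound the cost in terms of the slip.

\begin{lemma}\label{lem:cost}
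It holds that $\cost\le2\cdot\OPT+2\sum_{j=1}^k\Sigma_j/\mu_j$.
\end{lemma}
\begin{proof}
Let $I$ and $R$ be the total lengths of the edges inserted into and removed from $F$, counted with multiplicity. By the triangle inequality, $\cost\le I+R=d(F_T)+2R$. By Claim~\ref{cl:invariant},
\[
d(F_T)\le\sum_{e\in F_T}g_T(e)=\sum_vp_T(v)-\sum_iq_T(i)\le\sum_{e\in M_T}g_T(e)\le2\cdot\OPT.
\]

To bound $R$, follow an edge $e$ from an insertion to the next removal, and consider
\[
\varphi=\min\Bigl(d(e),\ \frac{g(e)-c(e)}{\mu_{\lambda(e)}}\Bigr).
\]
The arcs of $P$ have weight $0$ after line~\ref{line:prices}. So $g(e)=\alpha_{\lambda(e)}c(e)$ and $\varphi=d(e)$ at the insertion, while $g(e)=c(e)$ and $\varphi=0$ at the removal. Lines~\ref{line:markers} and~\ref{line:costs} together never decrease $\varphi$. Indeed, if $c(e)$ is unchanged, then the denominator can only shrink, and if $c(e)$ is raised, then afterwards $g(e)=\alpha_{\lambda(e)}c(e)$ and $\varphi=d(e)$. A slip of $z$ at level $j$ decreases $\varphi$ by at most $z/\mu_j$. Summing over all removals gives $R\le\sum_j\Sigma_j/\mu_j$.
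\end{proof}

The rest of the analysis shows that the slip decays exponentially with the level.

\begin{lemma}\label{lem:slip}
For $1\le j\le k$, it holds that
\[
\Sigma_j\le(j+2)\,2^{2-j}\Bigl(2+2\sum_{\ell=1}^{k-1}\mu_\ell\Bigr)\Phi_T.
\]
\end{lemma}

Section~\ref{sec:potential} proves two lower bounds on the growth of the potential. Section~\ref{sec:prices} turns them into upper bounds on prices, and Section~\ref{sec:slip} deduces Lemma~\ref{lem:slip}.

\subsubsection{Growth of the Potential}\label{sec:potential}

\begin{lemma}\label{lem:window}
For $0\le x<u\le T$, it holds that
\[
\sum_{(i,v)\in M_u:\ v>x}\omega_{\rho_u(i)}\,c_u(i,v)\le\Phi_u-\Phi_x.
\]
In particular, the potential is non-decreasing.
\end{lemma}
\begin{proof}
Since $x<T$, the value $\Phi_x$ is the minimum weighted cost of an $x$-matching under $c_x$. One candidate is $M_u|_x$. Its ranks are at most $\rho_u$ by Lemma~\ref{lem:rank}(iii), and $c_x\le c_u$. So $\Phi_x$ is at most the sum of the terms of $\Phi_u$ with $v\le x$.
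\end{proof}

The next lemma is the reason for our choice of weights.

\begin{lemma}\label{lem:path}
Let $0\le x<t\le u\le T$ and $J\ge1$. Let $v_0,i_0,\dots,v_m,i_m$ be an $M_u$-path in $G_t$ with $v_0>x$ and with $\rho_u(i_h)\ge J$ for all $h$. Then
\[
\sum_{h=0}^m\alpha_{\rho_u(i_h)}\,c_t(i_h,v_h)-\sum_{h=0}^{m-1}c_t(i_h,v_{h+1})\le\frac{\Phi_u-\Phi_x}{\omega_{J-1}}.
\]
\end{lemma}
\begin{proof}
Write $\rho=\rho_u$, $a_h=c_t(i_h,v_h)$ and $b_h=c_t(i_h,v_{h+1})$, with $b_m=0$. We first show that every $\theta\in\{i_0,\dots,i_m\}$ satisfies
\begin{equation}\label{eq:threshold}
\sum_{h:\ i_h\ge\theta}\omega_{\rho(i_h)-1}\bigl(\alpha_{\rho(i_h)}a_h-b_h\bigr)\le\Phi_u-\Phi_x.
\end{equation}

Let $f$ be the first index with $i_f\le\theta$. Starting from $M_u$, remove the edges $(i_h,v_h)$ for $h\le f$ and add the edges $(i_h,v_{h+1})$ for $h<f$. Only the pick-up $v_0$ loses its partner. Since $v_0>x$, discarding all pick-ups after $x$ leaves an $x$-matching $N$.

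The matching $N$ uses no drop-off that is free in $M_u$. It does not use $i_f$ either, although $M_u$ does. As $i_f\le\theta$, every drop-off $i\le x$ satisfies
\[
\rho_N(i)\le\rho(i)-\mathbf 1[i\ge\theta].
\]
The added edges have $i_h>\theta$ by the choice of $f$. The minimality of $\Phi_x$ and $c_x\le c_t\le c_u$ now give
\begin{align*}
\Phi_x&\le\sum_{(i,v)\in M_u|_t}\omega_{\rho(i)-\mathbf 1[i\ge\theta]}\,c_t(i,v)+\sum_{h<f}\omega_{\rho(i_h)-1}\,b_h\\
&\le\Phi_u-\sum_{h:\ i_h\ge\theta}\bigl(\omega_{\rho(i_h)}-\omega_{\rho(i_h)-1}\bigr)a_h+\sum_{h:\ i_h\ge\theta}\omega_{\rho(i_h)-1}\,b_h.
\end{align*}
Since $\omega_j-\omega_{j-1}=\alpha_j\omega_{j-1}$, this is~\eqref{eq:threshold}.

It remains to remove the weights. List the drop-offs of the path in decreasing order. In this order, let $w_0,\dots,w_m$ be the values $\omega_{\rho(i_h)-1}$, and let $z_0,\dots,z_m$ be the values $\alpha_{\rho(i_h)}a_h-b_h$. Since $\rho$ is non-increasing, $\omega_{J-1}\le w_0\le\dots\le w_m$. By~\eqref{eq:threshold}, each partial sum $Z_n=w_0z_0+\dots+w_nz_n$ is at most $\Phi_u-\Phi_x$, which is non-negative. Summation by parts yields
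\[
\sum_{n=0}^mz_n=\sum_{n=0}^{m-1}Z_n\Bigl(\frac1{w_n}-\frac1{w_{n+1}}\Bigr)+\frac{Z_m}{w_m}\le\frac{\Phi_u-\Phi_x}{w_0}\le\frac{\Phi_u-\Phi_x}{\omega_{J-1}}.\qedhere
\]
\end{proof}

\subsubsection{Prices and Phases}\label{sec:prices}

The price of a reached pick-up is bounded by an expression like the one in Lemma~\ref{lem:path}, with levels in place of ranks.

\begin{lemma}\label{lem:reached}
Suppose that pick-up $v$ is reached in step $t$, and let $t\le u\le T$. Then there is an $M_u$-path $v_0,i_0,\dots,v_m,i_m$ in $G_t$ with $v_0=v$ such that
\[
p_t(v)\le\sum_{h=0}^m\alpha_{\lambda_t(i_h,v_h)}\,c_t(i_h,v_h)-\sum_{h=0}^{m-1}c_t(i_h,v_{h+1}).
\]
\end{lemma}
\begin{proof}
Let $F'$ be the symmetric difference of $F_{t-1}$ with a shortest path from pick-up $t$ to pick-up $v$ in the residual graph of line~\ref{line:search}. (The path is empty if $v=t$.) Then $F'$ is a matching that covers all pick-ups of $G_t$ except $v$, and it covers the same drop-offs as $F_{t-1}$. By Claim~\ref{cl:invariant}, its edges satisfy $g_t(e)\ge c_t(e)$, and the drop-offs it does not cover have $q_t=0$.

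Start at $v$ and alternately follow edges of $M_u$ and $F'$. Both are matchings and $F'$ misses $v$, so no vertex repeats. Every pick-up is covered by $M_u$, so the walk ends at a drop-off $i_m$ not covered by $F'$. Therefore
\[
p_t(v)=p_t(v_0)-q_t(i_m)=\sum_{h=0}^mg_t(i_h,v_h)-\sum_{h=0}^{m-1}g_t(i_h,v_{h+1}).
\]
Apply Claim~\ref{cl:invariant}(i) to the first sum and $g_t\ge c_t$ to the second.
\end{proof}

To compare levels with ranks, we divide time into phases. A \emph{$j$-phase} is an interval of steps $(x,y]$, where $x<y$ are consecutive values taken by the marker $\tau_j$. In each step of this phase, $\tau_j=x$ during lines~\ref{line:search}--\ref{line:leader}.

From here to the end of the proof of Lemma~\ref{lem:slip}, fix $j$. Let $0=t_0<t_1<\dots<t_K=T$ be the values taken by $\tau_j$, and set $t_{K+1}=T$. We analyze the phase $(t_n,t_{n+1}]$ using the leader at the end of the \emph{next} phase. By line~\ref{line:markers} and the convention for step $T$,
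\begin{equation}\label{eq:highrank}
\rho_{t_{n+2}}(t_{n+1})\ge j\qquad(0\le n<K).
\end{equation}
For $2\le\ell\le k$, let $(\beta_{n,\ell},\gamma_{n,\ell}]$ be the $\ell$-phase that contains step $t_n+1$. Let $L_n$ be the set of those $\ell$ for which $\gamma_{n,\ell}\le t_{n+2}$. The \emph{budget} of the phase $(t_n,t_{n+1}]$ is
\[
A_n=\Phi_{t_{n+2}}-\Phi_{t_n}+\frac12\sum_{\ell\in L_n}\mu_{\ell-1}\bigl(\Phi_{t_{n+2}}-\Phi_{\beta_{n,\ell}}\bigr).
\]
The sum over $L_n$ will pay for edges whose level lags behind their rank.

\begin{lemma}\label{lem:budget}
It holds that $\sum_{n=0}^{K-1}A_n\le\bigl(2+2\sum_{\ell=1}^{k-1}\mu_\ell\bigr)\Phi_T$.
\end{lemma}
\begin{proof}
We count how often each increment $\Phi_t-\Phi_{t-1}\ge0$ is used. Every step lies in $(t_n,t_{n+2}]$ for at most two values of $n$, so $\sum_n(\Phi_{t_{n+2}}-\Phi_{t_n})\le2\Phi_T$.

Now fix $\ell$ and a step $t$. If $\ell\in L_n$ and $t\in(\beta_{n,\ell},t_n]$, then $\gamma_{n,\ell}$ is the last step of the $\ell$-phase containing $t$, and it lies in $(t_n,t_{n+2}]$. This again leaves at most two values of $n$. Hence
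\[
\sum_{n:\ \ell\in L_n}\bigl(\Phi_{t_{n+2}}-\Phi_{\beta_{n,\ell}}\bigr)\le4\Phi_T.
\]
Multiplying by $\mu_{\ell-1}/2$ and summing over $\ell$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:price}
Let $t_n<v\le y\le t_{n+1}$ and $J=\rho_{t_{n+2}}(y-1)$. Then $p_y(v)\le A_n/\omega_{J-1}$.
\end{lemma}
\begin{proof}
Write $u=t_{n+2}$. Pick-up $v$ is reached in step $v$. Let $t\in[v,y]$ be the last step up to $y$ in which it is reached, so that $p_y(v)=p_t(v)$. Take the $M_u$-path given by Lemma~\ref{lem:reached} and write $e_h=(i_h,v_h)$. We have $i_h\le y-1$ and thus $\rho_u(i_h)\ge J$ for all $h$. By Lemma~\ref{lem:path} with $x=t_n$,
\begin{equation}\label{eq:excess}
p_t(v)\le\frac{\Phi_u-\Phi_{t_n}}{\omega_{J-1}}+\sum_{h=0}^m\bigl(\alpha_{\lambda_t(e_h)}-\alpha_{\rho_u(i_h)}\bigr)c_t(e_h).
\end{equation}

A term of the last sum can be positive only if $\lambda_t(e_h)<\rho_u(i_h)$. Fix $\ell\in\{2,\dots,k\}$, and let $H_\ell$ be the set of such indices $h$ with $\lambda_t(e_h)=\ell-1$. Suppose $h\in H_\ell$. By the definition of levels, $i_h$ exceeds the value of $\tau_\ell$ during the search in step $t$, and this value is at least $\beta_{n,\ell}$. Thus
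\[
v_h>i_h>\beta_{n,\ell}\qquad\text{and}\qquad\rho_u(\beta_{n,\ell})\ge\rho_u(i_h)\ge\ell.
\]
By the second statement, line~\ref{line:markers} moves $\tau_\ell$ away from $\beta_{n,\ell}$ in step $u$ at the latest. So $H_\ell$ is empty unless $\ell\in L_n$. By the first statement and Lemma~\ref{lem:window},
\[
\sum_{h\in H_\ell}c_t(e_h)\le\sum_{h\in H_\ell}c_u(e_h)\le\frac{\Phi_u-\Phi_{\beta_{n,\ell}}}{\omega_J}\le\frac{\Phi_u-\Phi_{\beta_{n,\ell}}}{2\omega_{J-1}}.
\]
For $h\in H_\ell$, the coefficient of $c_t(e_h)$ in~\eqref{eq:excess} is at most $\mu_{\ell-1}$. Summing over $\ell\in L_n$ gives the lemma.
\end{proof}

\subsubsection{Slip}\label{sec:slip}

For $0\le x<y\le T$, define the \emph{balance} of the interval $(x,y]$ as
\[
B(x,y)=\sum_{x<v\le y}p_y(v)-\sum_{x<i\le y}q_y(i).
\]
The next lemma relies on the fact that prices never fall.

\begin{lemma}\label{lem:balance}
Let $0=x_0<x_1<\dots<x_m=T$ be a sequence that contains $t_0,\dots,t_K$. Then $\Sigma_j\le\sum_{h=1}^mB(x_{h-1},x_h)$.
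\end{lemma}
\begin{proof}
For $0\le x\le t$, let $\Gamma_t(x)=\sum_{i\le x}q_t(i)-\sum_{v\le x}p_t(v)$. Consider a step $t\in(x_{h-1},x_h]$, write $x=x_{h-1}$, and let $\Delta p,\Delta q\ge0$ be the price changes in this step. The matching $F_{t-1}$ joins each pick-up $v\le x$ to a drop-off $i\le x$. Therefore
\[
\sum_{(i,v)\in F_{t-1}:\ i\le x}\bigl(\Delta q(i)-\Delta p(v)\bigr)\le\sum_{i\le x}\Delta q(i)-\sum_{v\le x}\Delta p(v)=\Gamma_t(x)-\Gamma_{t-1}(x).
\]
The terms on the left are slips, so they are non-negative. They include the slips of all edges of level $j$, because such edges have $i\le\tau_j\le x$. Summing over all steps and regrouping gives
\begin{align*}
\Sigma_j&\le\sum_{h=1}^m\bigl(\Gamma_{x_h}(x_{h-1})-\Gamma_{x_{h-1}}(x_{h-1})\bigr)\\
&=\sum_{h=1}^m\bigl(\Gamma_{x_h}(x_{h-1})-\Gamma_{x_h}(x_h)\bigr)+\Gamma_T(T)-\Gamma_0(0).
\end{align*}
The $h$-th term of the last sum is $B(x_{h-1},x_h)$. Finally, $\Gamma_0(0)=0$, and $\Gamma_T(T)=-\sum_{e\in F_T}g_T(e)\le0$ by Claim~\ref{cl:invariant}.
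\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slip}]
Consider a phase $(t_n,t_{n+1}]$ and write $u=t_{n+2}$. Split the phase into \emph{blocks}, the maximal intervals of steps $t$ on which $\rho_u(t-1)$ is constant. Since $\rho_u$ is non-increasing, different blocks have different values, and by~\eqref{eq:highrank} all these values are at least $j$.

Let $(x,y]$ be a block with value $J$, so that $\rho_u(x)=\rho_u(y-1)=J$. By Lemma~\ref{lem:rank}(ii), $M_u$ matches at most $J$ pick-ups of the block to drop-offs $i\le x$. By Lemma~\ref{lem:price}, each of these pick-ups has $p_y(v)\le A_n/\omega_{J-1}$. The other pick-ups of the block are matched to drop-offs in $(x,y-1]$, which have rank $J$. Let $E$ be the set of these edges. By Claim~\ref{cl:invariant}(i) and Lemma~\ref{lem:window},
\[
\sum_{e\in E}g_y(e)\le2\sum_{e\in E}c_u(e)\le\frac{2(\Phi_u-\Phi_{t_n})}{\omega_J}\le\frac{A_n}{\omega_{J-1}}.
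\]
The remaining drop-offs in $(x,y]$ have non-negative prices. Hence
\[
B(x,y)\le\frac{(J+1)A_n}{\omega_{J-1}}\le(J+1)\,2^{1-J}A_n.
\]

The balances of the blocks of this phase therefore add up to at most
\[
A_n\sum_{J\ge j}(J+1)\,2^{1-J}=(j+2)\,2^{2-j}A_n.
\]
Now apply Lemma~\ref{lem:balance} to the endpoints of the blocks of all $j$-phases, and use Lemma~\ref{lem:budget}.
\end{proof}

It remains to choose the tolerances. The following statement implies Theorem~\ref{thm:main}.

\begin{theorem}
With $\mu_j=1/j^2$, \ouralg satisfies $\cost\le2^{k+13}\cdot\OPT$ on every instance of the hard $k$-taxi problem.
\end{theorem}
\begin{proof}
We have $\sum_j\mu_j\le\pi^2/6$. This gives $2+2\sum_\ell\mu_\ell\le5.3$ and
\[
\omega_k=2^k\prod_{j=1}^k\Bigl(1+\frac{\mu_j}2\Bigr)\le e^{\pi^2/12}\,2^k\le2.3\cdot2^k.
\]
From $\sum_{j\ge1}j^22^{-j}=6$ and $\sum_{j\ge1}j^32^{-j}=26$ we get $\sum_{j\ge1}j^2(j+2)2^{2-j}=152$. By Lemmas~\ref{lem:cost} and~\ref{lem:slip} and inequality~\eqref{eq:final},
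\[
\cost\le2\cdot\OPT+2\cdot152\cdot5.3\cdot\Phi_T\le\bigl(2+7412\cdot2^k\bigr)\OPT\le2^{k+13}\cdot\OPT.\qedhere
\]
\end{proof}

\section{Conclusion and Open Questions}

The deterministic competitive ratio of the $k$-taxi problem on general metrics is $\Theta(2^k)$. Up to a constant factor, general metrics are thus no harder than hierarchically separated trees, and the $k$-taxi problem is no harder than layered graph traversal.

We have not determined the exact ratio for any $k\ge3$. For three taxis it lies between $21+4\sqrt5$ and $284/9$. Coester and Tudose~\cite{CT26} conjecture that $D_k$ is the exact ratio for layered graph traversal, and one may ask the same for the $k$-taxi problem.

A second question concerns running time. The leader can be computed by trying all sets of $k$ free drop-offs and solving an assignment problem for each. This takes polynomial time for fixed $k$, whereas the algorithm of Theorem~\ref{thm:single} is polynomial in $k$ as well. We do not know whether ratio $O(2^k)$ can be achieved that efficiently.

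Finally, the exponential lower bounds need an adaptive adversary. Against oblivious adversaries, the best lower bound we know of is $\Omega(\log^2k)$, inherited from the $k$-server problem~\cite{BCR23}. It remains open whether a randomized algorithm can achieve a subexponential ratio on all metrics.

\appendix

\section{\ouralg with a Single Tolerance}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Run \ouralg with $\alpha_j=\alpha$ for all $j$, so that $\omega_j=(1+\alpha)^j$. By Claim~\ref{cl:invariant}(i), line~\ref{line:costs} never changes a cost. The levels do not affect the residual graph, so lines~\ref{line:leader}--\ref{line:costs} are needed only for the analysis. With the conventions of Section~\ref{sec:analysis}, we have $\Phi_T=(1+\alpha)^k\,\OPT$.

We claim that in every step $t$,
\begin{equation}\label{eq:singleStep}
p_t(t)\le\frac{\alpha}{1+\alpha}\,(\Phi_t-\Phi_{t-1}).
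\end{equation}
Suppose first that $M_t$ contains the edge $e=(t-1,t)$. Drop-off $t-1$ is free in $F_{t-1}$, so $q_t(t-1)=0$ and $p_t(t)=g_t(e)\le\alpha d(e)$. Lemma~\ref{lem:window} gives $(1+\alpha)d(e)\le\Phi_t-\Phi_{t-1}$, and~\eqref{eq:singleStep} follows. Otherwise, drop-offs $t-1$ and $t$ are both free in $M_t$, so every drop-off covered by $M_t$ has rank at least $2$. Lemmas~\ref{lem:reached} and~\ref{lem:path} with $u=v=t$, $x=t-1$ and $J=2$ then give $p_t(t)\le(\Phi_t-\Phi_{t-1})/(1+\alpha)$, which is stronger than~\eqref{eq:singleStep}.

Let $I_t$ and $R_t$ be the total lengths of the edges inserted into and removed from $F$ in step $t$. The inserted edges have $g_t(e)=\alpha d(e)$, the removed edges have $g_t(e)=d(e)$, and $q_t(i^*)=0$. Taking the alternating sum of the gaps along $P$ gives $p_t(t)=\alpha I_t-R_t$. With $I=\sum_tI_t$ and $R=\sum_tR_t$, summing~\eqref{eq:singleStep} yields
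\[
\frac{\alpha-1}2\,(I+R)+\frac{\alpha+1}2\,(I-R)=\alpha I-R\le\alpha(1+\alpha)^{k-1}\,\OPT.
\]
The theorem follows because $\cost\le I+R$ and $I-R=d(F_T)\ge\OPT$.
\end{proof}

\begin{thebibliography}{BBCS21}

\bibitem[BBCS21]{BBCS21}
S\'ebastien Bubeck, Niv Buchbinder, Christian Coester, and Mark Sellke.
\newblock Metrical service systems with transformations.
\newblock In \emph{ITCS}, 2021.

\bibitem[BCN23]{BCN23}
Niv Buchbinder, Christian Coester, and Joseph (Seffi) Naor.
\newblock Online $k$-taxi via Double Coverage and time-reverse primal-dual.
\newblock \emph{Mathematical Programming}, 197(2):499--527, 2023.

\bibitem[BCR23]{BCR23}
S\'ebastien Bubeck, Christian Coester, and Yuval Rabani.
\newblock The randomized $k$-server conjecture is false!
\newblock In \emph{STOC}, 2023.

\bibitem[Bur96]{Bur96}
William~R. Burley.
\newblock Traversing layered graphs using the work function algorithm.
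\newblock \emph{Journal of Algorithms}, 20(3):479--511, 1996.

\bibitem[CHP26]{CHP26}
Christian Coester, Yichen Huang, and Tze-Yang Poon.
\newblock The online $k$-taxi problem is competitive on all metrics.
\newblock arXiv:2611.06684, 2026.

\bibitem[CK19]{CK19}
Christian Coester and Elias Koutsoupias.
\newblock The online $k$-taxi problem.
\newblock In \emph{STOC}, 2019.

\bibitem[CKZ26]{CKZ26}
Christian Coester, Elias Koutsoupias, and Marek Zbysi\'nski.
\newblock The $k$-server conjecture is true.
\newblock arXiv:2609.15979, 2026.

\bibitem[CP26]{CP26}
Christian Coester and Tze-Yang Poon.
\newblock Online 3-taxi on general metrics.
\newblock In \emph{SODA}, 2026. arXiv:2510.25861.

\bibitem[CT26]{CT26}
Christian Coester and Alexa Tudose.
\newblock Chasing small sets optimally against adaptive adversaries.
\newblock arXiv:2605.10927, 2026.

\bibitem[FRR90]{FRR90}
Amos Fiat, Yuval Rabani, and Yiftach Ravid.
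\newblock Competitive $k$-server algorithms.
\newblock In \emph{FOCS}, 1990.

\bibitem[GKP24]{GKP24}
Anupam Gupta, Amit Kumar, and Debmalya Panigrahi.
\newblock Poly-logarithmic competitiveness for the $k$-taxi problem.
\newblock In \emph{SODA}, 2024.

\bibitem[Kuh55]{Kuh55}
Harold~W. Kuhn.
\newblock The Hungarian method for the assignment problem.
\newblock \emph{Naval Research Logistics Quarterly}, 2:83--97, 1955.

\bibitem[Rag16]{Rag16}
Sharath Raghvendra.
\newblock A robust and optimal online algorithm for minimum metric bipartite matching.
\newblock In \emph{APPROX/RANDOM}, 2016.

\end{thebibliography}

\end{document}
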